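\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Cat}{\mathrm{Cat}}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{The Extrinsic Penrose Inequality in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M\subset\R^{n+1}$, $n\geq2$, be a domain with smooth mean-convex boundary $S$. Suppose that one end of $M$ is the region above a graph whose slope tends to zero. Let $m_+(S)$ be the extrinsic mass of this end, and let $A_S$ be the least area needed to cut it off from the other ends. We prove
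\[
m_+(S)\geq\Bigl(\frac{A_S}{\omega_n}\Bigr)^{\frac{n-1}{n}},
\]
where $\omega_n$ is the volume of the unit $n$-ball. The dimension, the topology, and the other ends are arbitrary, and no decay rate is assumed. Equality holds exactly for the half-space and for domains in which a least-area cut has a half-catenoid as its exterior. The inequality also holds in the presence of a horizon, which may be singular. This extends the theorems of Eichmair--Koerber and Li from $\R^3$ to every dimension.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

The Riemannian Penrose inequality bounds the ADM mass of an asymptotically flat manifold of nonnegative scalar curvature from below by the area of its horizon. It refines the positive mass theorem of Schoen and Yau \cite{SY79}. It was proved in dimension three by Huisken--Ilmanen \cite{HI} and Bray \cite{Bray}, up to dimension seven by Bray--Lee \cite{BrayLee}, and recently in all dimensions by Bi--Zhu \cite{BiZhu}. Zhu \cite{Zhu} found a three-dimensional version in which the least area of a separating surface takes the place of the horizon. For manifolds with noncompact boundary, see \cite{ABL,Koerber,EKdoubling,LiPMT}.

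In the extrinsic counterpart of this theory, introduced by Volkmann \cite{Volkmann}, the manifold is replaced by a mean-convex surface in $\R^3$ and the Schwarzschild metric by the half-catenoid. Huisken conjectured that the mass is at least $\sqrt{|D|/\pi}$, where $D$ is the outermost free-boundary minimal surface. Eichmair and Koerber \cite{EK} proved this by discovering a monotone quantity along minimizing capillary surfaces. Li \cite{Li} then removed the horizon. For a planar mean-convex surface with finitely many ends, one of them asymptotically flat with integrable mean curvature, Li proved $m_+(S)\geq\sqrt{A_S/\pi}$ and the corresponding rigidity.

Both proofs use two facts that are special to surfaces. The monotonicity comes from the Gauss--Bonnet theorem, and the minimizers are smooth by Taylor's theorem \cite{Taylor}. In high dimensions, capillary minimizers can be singular in the interior and at the boundary \cite{FTW}. To our knowledge, the sharp inequality has not been proved in any dimension above that of \cite{EK,Li}. We prove it in all dimensions. We also remove the assumptions on the topology, the number of ends, and the rate of decay.

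Let $n\geq2$, write $x=(y,x_{n+1})\in\R^n\times\R$, and set $e=e_{n+1}$. Let $M\subset\R^{n+1}$ be a connected open set lying on one side of its boundary $S$, a smooth properly embedded hypersurface. We do not assume that $S$ is connected. Let $\nu_S$ be the outward unit normal and $H_S=\Div_S\nu_S$.

\begin{definition}
\label{def:end}
We say that $M$ has an \emph{asymptotically flat end} if, after a rigid motion, there are $R_0>0$ and $\psi\in C^\infty(\R^n)$ such that $|D\psi(y)|\to0$ as $|y|\to\infty$ and
\[
M_+:=\{x_{n+1}>\psi(y)\}\setminus\overline{B_{R_0}}\subset M,
\qquad
S_+:=\{x_{n+1}=\psi(y)\}\setminus\overline{B_{R_0}}\subset S.
\]
Its \emph{extrinsic mass} is
\begin{equation}
m_+(S)=\lim_{r\to\infty}\frac1{n\omega_n r}\int_{|y|=r}\frac{y\cdot D\psi}{\sqrt{1+|D\psi|^2}}\,d\HH^{n-1}.
\label{eq:mass}
\end{equation}
\end{definition}

On $S_+$ we have $H_S=\Div(D\psi/\sqrt{1+|D\psi|^2})$. If $H_S\geq0$ there, the expression in \eqref{eq:mass} is nondecreasing for large $r$, so the limit exists in $(-\infty,\infty]$. If $|D\psi|=O(|y|^{-\tau})$ with $\tau>(n-1)/3$, the square root can be dropped. For $n=2$ we thus recover the mass of \cite{Volkmann,EK,Li}.

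To treat the inequalities with and without a horizon together, we fix a region that every separator must enclose. We write $P(E;U)$ for the perimeter of $E$ in an open set $U$.

\begin{definition}
\label{def:horizon}
A \emph{horizon region} is an open set $E_0\subset M\setminus M_+$ of locally finite perimeter, possibly empty, such that $D=\overline{M\cap\partial E_0}$ is compact and one of the following holds.
\begin{enumerate}
\item[(a)] $D$ is a smooth properly embedded minimal hypersurface in $\overline M$ meeting $S$ orthogonally, and $E_0$ lies on one side of $D$.
\item[(b)] Every point of $D$ is the center of a ball $B$ such that $P(E_0;M\cap B)\leq P(F;M\cap B)$ for all $F\subset M$ with $F\triangle E_0\Subset B$.
\end{enumerate}
We say that $S$ is \emph{mean-convex outside $E_0$} if $H_S\geq0$ on $S\setminus\overline{E_0}$ in case (a), and if $H_S\geq0$ on a neighborhood in $S$ of $S\cap\overline{M\setminus E_0}$ in case (b).
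\end{definition}

Case (b) admits singular horizons, at the price of a slightly stronger mean-convexity assumption. The horizon-free setting is $E_0=\varnothing$, with $H_S\geq0$ on $S$. We may always enlarge $R_0$, and we do so to arrange that $S_+\cap\overline{E_0}=\varnothing$.

\begin{definition}
\label{def:inner}
Set $E_*=M\setminus M_+$. An \emph{inner end region} is a set $E\subset M$ of locally finite perimeter in $\R^{n+1}$ such that $E_0\subset E$ and $E\triangle E_*$ is bounded. We denote the class of these sets by $\mathscr C$ and define
\[
A_S=\inf_{E\in\mathscr C}P(E;M).
\]
\end{definition}

Thus an inner end region contains the horizon region and a tail of every other end, and it omits a tail of $M_+$.

For $\ell>0$, let $\psi_\ell(y)=0$ for $|y|\leq\ell$ and
\[
\psi_\ell(y)=\int_\ell^{|y|}\frac{\ell^{n-1}\,dr}{\sqrt{r^{2n-2}-\ell^{2n-2}}}\qquad\text{for }|y|\geq\ell.
\]
The graph of $\psi_\ell$ is the union of the \emph{waist disk} $D_\ell=\{(y,0):|y|\leq\ell\}$ and the \emph{half-catenoid} $\Cat_\ell^+$. We set $K_\ell=\{x_{n+1}>\psi_\ell(y)\}$ and write $\Cat_\ell$ for the complete catenoid. Its unit normal $N$ satisfies
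\begin{equation}
|y|^{n-1}\sqrt{1-(N\cdot e)^2}=\ell^{n-1},
\label{eq:catenoid}
\end{equation}
and its mass is $\ell^{n-1}$.

\begin{theorem}
\label{thm:main}
Let $n\geq2$, let $M\subset\R^{n+1}$ have an asymptotically flat end, and let $E_0$ be a horizon region, possibly empty. If $S$ is mean-convex outside $E_0$, then
\begin{equation}
m_+(S)\geq\Bigl(\frac{A_S}{\omega_n}\Bigr)^{\frac{n-1}{n}}.
\label{eq:main}
\end{equation}
If $A_S=0$, equality holds if and only if $E_0=\varnothing$ and $M$ is a half-space. If $A_S>0$, equality holds if and only if there is $\ell>0$ such that, after a translation,
\[
\Cat_\ell^+\subset S,\qquad K_\ell\cup(D_\ell\setminus\partial D_\ell)\subset M,
\]
and $M\setminus\overline{K_\ell}$ is an inner end region attaining $A_S$. In this case $D_\ell$ is the only compact free-boundary minimal hypersurface in $\overline{K_\ell}$.
\end{theorem}

Call the horizon $D$ \emph{outer-minimizing} if $E_0\in\mathscr C$ and $E_0$ attains $A_S$, and \emph{strictly outer-minimizing} if no other inner end region does. This is the customary hypothesis on a horizon in higher dimensions; compare \cite{BrayLee}. Theorem~\ref{thm:main} immediately gives Huisken's inequality in every dimension.

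\begin{corollary}
\label{cor:horizon}
In the setting of Theorem~\ref{thm:main}, a nonempty outer-minimizing horizon satisfies $m_+(S)\geq(P(E_0;M)/\omega_n)^{(n-1)/n}$. If it is strictly outer-minimizing, equality holds if and only if $M\setminus E_0$ agrees with a translate of some $K_\ell$ up to a null set.
\end{corollary}

The next consequence extends to all dimensions the characterization of the catenoid by flux and neck size in \cite{EK}.

\begin{corollary}
\label{cor:minimal}
Suppose that $M$ has an asymptotically flat end, $E_0=\varnothing$, and $S$ is connected and minimal. Then \eqref{eq:main} is strict unless $S$ is a hyperplane or a catenoid, and in these two cases equality holds.
\end{corollary}

\begin{remark}
The hypotheses of \cite[Theorem~1.4]{Li} imply ours, with $n=2$ and $E_0=\varnothing$. There $A_S$ is defined using smooth separators without closed components. The two infima agree: inner end regions can be approximated in perimeter by smooth ones transverse to $S$, and in a punctured ball closed components can be discarded. So Theorem~\ref{thm:main} contains that result.
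\end{remark}

The proof follows the capillary scheme of \cite{EK}. For $c=\cos\theta\in(0,1)$, we minimize area minus $c$ times wetted area, obtain a hypersurface $\Sigma_c$, and show that
\[
\mu(c)=\sin\theta\,\Bigl(\frac{|\Sigma_c|}{\omega_n}\Bigr)^{\frac{n-1}{n}}
\]
is nondecreasing. The new ingredient is the normal speed used in the second variation. It is locally constant in \cite{EK}. We take instead
\[
f=\Bigl(|\nabla u|^2+\frac{2u}{n}\Bigr)^{1/2},
\qquad \Delta u=-1\ \text{on }\Sigma_c,\quad u=0\ \text{on }\partial\Sigma_c.
\]
Here $f^2$ is Weinberger's $P$-function \cite{Weinberger}. On a smooth minimal hypersurface with second fundamental form $h$, outward conormal $\eta$, and boundary mean curvature $H_\partial$, it turns out that
\[
\Delta f+|h|^2f\geq0,\qquad
\partial_\eta f+H_\partial f=\frac{n-1}{n},\qquad
\int_{\partial\Sigma_c}f=|\Sigma_c|.
\]
These three relations replace both the Gauss--Bonnet theorem and the isoperimetric inequality in the monotonicity argument, whatever the topology. The computation is related to those of Reilly \cite{Reilly} and Ros \cite{Ros}, and to Schoen and Yau's use of the gradient of a harmonic function in the stability inequality \cite{SY76}. To carry it across the singular set, we use the mean convexity of $S$ a second time, to show that an approximation of $u$ vanishes linearly even at singular boundary points.

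Section~\ref{sec:preliminaries} constructs the minimizers. Section~\ref{sec:inequality} proves the monotonicity and bounds the limit of $\mu$ by the mass. Section~\ref{sec:rigidity} treats equality. The appendix contains the cutoff functions and the variation formulas.

\section{Preliminaries}
\label{sec:preliminaries}

The hypotheses of Theorem~\ref{thm:main} are in force from now on. We refer to \cite{Maggi} for sets of finite perimeter. For $F\subset M$, let $|F|_S$ be the integral over $S$ of the trace of $\chi_F$, so that $P(F;\R^{n+1})=P(F;M)+|F|_S$. For $E\in\mathscr C$ and $c\in(0,1)$, define
\[
\mathfrak s(E)=|E\setminus E_*|_S-|E_*\setminus E|_S,
\qquad
\mathfrak J_c(E)=P(E;M)-c\,\mathfrak s(E).
\]
We always write $c=\cos\theta$ with $\theta\in(0,\pi/2)$. The parameter $t$ of \cite{EK,Li} is given by $c=\tanh t$.

\begin{lemma}
\label{lem:positive}
If $E_0\neq\varnothing$, then $A_S>0$.
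\end{lemma}

\begin{proof}
Suppose that $E_i\in\mathscr C$ and $P(E_i;M)\to0$. Since $M$ is connected and $E_0\subset E_i$, we have $\chi_{E_i}\to1$ in $L^1_{\mathrm{loc}}(M)$. Choose a coordinate cube $V\Subset M_+$ such that all upward vertical rays from $V$ stay in $M_+$. For large $i$, at least half of the vertical lines through $V$ meet $E_i\cap V$ in positive length. Each of them leaves $E_i$ above $V$, because $E_i\cap M_+$ is bounded. By slicing, $P(E_i;M)$ is at least half the area of the base of $V$, a contradiction.
\end{proof}

The next proposition adapts the truncation and lattice arguments that Li \cite{Li} uses for the uncontrolled ends. A constant vector field allows us to apply them to $M_+$ as well, so that no barrier at infinity is needed.

\begin{proposition}
\label{prop:existence}
For every $c\in(0,1)$, the functional $\mathfrak J_c$ has a largest minimizer $E_c$ in $\mathscr C$. Set
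\[
a(c)=P(E_c;M),\qquad s(c)=\mathfrak s(E_c),\qquad j(c)=\mathfrak J_c(E_c).
\]
If $c<c'$, then $E_c\subset E_{c'}$ almost everywhere, and
\begin{gather}
0\leq c\bigl(s(c')-s(c)\bigr)\leq a(c')-a(c)\leq c'\bigl(s(c')-s(c)\bigr),
\label{eq:a-s}\\
j(c')-j(c)=-\int_c^{c'}s.
\label{eq:j-s}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1.} We first estimate tails. Fix $\bar c\in(c,1)$ and $R_1>R_0$ such that $-\nu_S\cdot e\geq\bar c$ on $S_+\setminus B_{R_1}$. For $E\in\mathscr C$ and $r>R_1$, set $F_r=(E\triangle E_*)\setminus\overline{B_r}$ and
\[
v(r)=|F_r|,\quad p=P(E;M\setminus\overline{B_r}),\quad
\sigma_+=|F_r\cap M_+|_S,\quad \sigma_-=|F_r\setminus M_+|_S.
\]
The contribution to $\mathfrak J_c(E)$ from outside $\overline{B_r}$ is $\Lambda(r)=p-c\sigma_++c\sigma_-$. For almost every $r$, the area of $(E\triangle E_*)\cap\partial B_r$ is $|v'(r)|$. The divergence theorem for the field $e$ on $F_r\cap M_+$ gives $\bar c\,\sigma_+\leq p+|v'|$. Hence
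\[
\Lambda+|v'|\geq(1-c/\bar c)(p+|v'|)+c\sigma_-.
\]
Since $P(F_r;\R^{n+1})\leq p+|v'|+\sigma_++\sigma_-$, the isoperimetric inequality yields
\begin{equation}
v^{\frac n{n+1}}\leq C(\Lambda+|v'|),\qquad C=C(n,c,\bar c).
\label{eq:tail}
\end{equation}

\medskip
\emph{Step 2.} We next prove existence. Let $R>R_1+1$. On the sets $E\in\mathscr C$ with $E\triangle E_*\subset B_R$, the functional $\mathfrak J_c$ differs by a constant from
\[
(1-c)P(E;M\cap B_{2R})+c\,P(M\setminus E;B_{2R}).
\]
So it has a minimizer $E$ in this class. Comparison with $E_*$ gives $\Lambda(r)\leq P(E_*;M)+|S\cap B_r|$. Applying \eqref{eq:tail} at some $r\in(R_1,R_1+1)$, we bound $v(R_1+1)$ independently of $R$. Comparison with $(E\cap B_r)\cup(E_*\setminus B_r)$ gives $\Lambda(r)\leq|v'(r)|$. Thus $v^{n/(n+1)}\leq-2Cv'$, and $v(R_2)=0$ for some $R_2$ independent of $R$. It follows that $\mathfrak J_c$ attains its infimum on $\mathscr C$, and that every minimizer agrees with $E_*$ outside $B_{R_2}$.

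\medskip
\emph{Step 3.} Finally, we order the minimizers. For $c\leq c'$ and $E,E'\in\mathscr C$, submodularity of the perimeter gives
\[
\mathfrak J_c(E\cap E')+\mathfrak J_{c'}(E\cup E')
\leq\mathfrak J_c(E)+\mathfrak J_{c'}(E')-(c'-c)|E\setminus E'|_S.
\]
So the union of a $\mathfrak J_c$-minimizer and a $\mathfrak J_{c'}$-minimizer minimizes $\mathfrak J_{c'}$. By compactness, some $\mathfrak J_c$-minimizer $E_c$ has maximal volume in $B_{R_2}$. Taking $c'=c$ shows that it contains all the others, and taking $c'>c$ shows that $E_c\subset E_{c'}$. The inequalities $\mathfrak J_c(E_c)\leq\mathfrak J_c(E_{c'})$ and $\mathfrak J_{c'}(E_{c'})\leq\mathfrak J_{c'}(E_c)$ give \eqref{eq:a-s}. They also give
\[
-(c'-c)s(c')\leq j(c')-j(c)\leq-(c'-c)s(c),
\]
which implies \eqref{eq:j-s}.
\end{proof}

Let $\Sigma_c\subset\overline M$ be the support of the perimeter measure of $E_c$ in $M$. It is compact. The function $\chi_{E_c}$ is almost everywhere equal to a locally constant function on $\overline M\setminus\Sigma_c$. Let $G_c\subset M$ and $S_c\subset S$ be the relatively open sets on which this function vanishes. We call $S_c$ the \emph{dry} part of $S$, and $S\setminus(S_c\cup\Sigma_c)$ the \emph{wet} part. The sets $G_c$ and $S_c$ decrease as $c$ increases, and $G_c\triangle M_+$ and $S_c\triangle S_+$ are bounded.

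\begin{lemma}
\label{lem:obstacle}
Every point of $\Sigma_c$ is the center of a ball in which $E_c$ minimizes $\mathfrak J_c$ without the constraint $E_0\subset E$. Moreover, $H_S\geq0$ on a neighborhood of $\overline{G_c}\cap S$.
\end{lemma}

\begin{proof}
Consider first case (b) of Definition~\ref{def:horizon}. The second assertion holds because $G_c\subset M\setminus E_0$. The first needs proof only at points of $D$. Let $B$ be a ball as in (b), let $F\triangle E_c\Subset B$, and compute all energies in $B$. The set $F\cap E_0$ has at least the perimeter of $E_0$ and wets no more of $S$. Therefore
\[
\mathfrak J_c(F)\geq\mathfrak J_c(F\cup E_0)+\mathfrak J_c(F\cap E_0)-\mathfrak J_c(E_0)\geq\mathfrak J_c(F\cup E_0)\geq\mathfrak J_c(E_c).
\]

In case (a), it suffices to show that $E_c$ contains a neighborhood of $D$ in $M$. Let $\nu_D$ point out of $E_0$, and put $\varphi=1+|x|^2$. Since $D$ meets $S$ orthogonally, $\varphi\nu_D$ extends to a compactly supported vector field tangent to $S$. Let $\Phi_\tau$ be its flow. For small $|\tau|$, the leaves $\Phi_\tau(D)$ foliate a neighborhood of $D$ in $\overline M$. Let $N$ be their unit normal. Since $\Delta_D\varphi=2n$, on $\Phi_\tau(D)$ we have
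\[
\Div N=-\tau(2n+|h_D|^2\varphi)+O(\tau^2),
\qquad N\cdot\nu_S=O(\tau)\ \text{ along }S.
\]
Choose $\tau>0$ so small that $\Div N<0$ and $|N\cdot\nu_S|\leq c$ on the leaves with parameter in $(0,\tau]$, and such that $\Phi_\tau(D)$ carries no perimeter of $E_c$. The divergence theorem on $U=\Phi_\tau(E_0)\setminus E_c$ gives
\[
\mathfrak J_c(E_c\cup U)-\mathfrak J_c(E_c)
=\HH^n\bigl(\Phi_\tau(D)\setminus E_c\bigr)-P\bigl(E_c;\Phi_\tau(E_0)\bigr)-c|U|_S
\leq\int_U\Div N.
\]
By minimality, $|U|=0$.
\end{proof}

We can now apply the regularity theory for local minimizers of the capillary energy in a smooth domain. It is due to Taylor \cite{Taylor}, De Philippis--Maggi \cite{DPM}, and Chodosh--Edelen--Li \cite[Theorem~1.1]{CEL} at the boundary, and is classical in the interior \cite[Part~III]{Maggi}. It provides a closed set $Z_c\subset\Sigma_c$ with
\begin{equation}
\dim(Z_c\cap S)\leq n-4,\qquad\dim(Z_c\cap M)\leq n-7,
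\label{eq:singular}
\end{equation}
where a negative bound means that the set is empty. The complement $\Sigma_c^\reg=\Sigma_c\setminus Z_c$ is a smooth embedded minimal hypersurface with boundary $\partial\Sigma_c^\reg=\Sigma_c^\reg\cap S$. Its unit normal $\nu$ pointing into $G_c$ satisfies $\nu\cdot\nu_S=-c$ along the boundary. In particular, $a(c)=|\Sigma_c|$, the regular part is dense in $\Sigma_c$, and $\Sigma_c\subset\overline{G_c}$.

Along $\partial\Sigma_c^\reg$, let $\eta$ be the outward conormal in $\Sigma_c$, and let $\bar\eta$ be the conormal in $S$ pointing into $S_c$. Then
\begin{equation}
\nu_S=\sin\theta\,\eta-\cos\theta\,\nu,\qquad
\bar\eta=\cos\theta\,\eta+\sin\theta\,\nu.
\label{eq:frame}
\end{equation}

Comparison of $E_c$ with $E_c\cup(M\cap B_r(x))$ gives, for all $x$ and almost every $r>0$,
\[
|\Sigma_c\cap B_r(x)|+c\,|G_c\cap B_r(x)|_S\leq\HH^n(G_c\cap\partial B_r(x)).
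\]
This has two consequences. First,
\begin{equation}
|\Sigma_c\cap B_r(x)|\leq C(n)r^n.
\label{eq:area-growth}
\end{equation}
Second, if $c\geq1/2$, the perimeter of $G_c\cap B_r(x)$ in $\R^{n+1}$ is at most $3\frac d{dr}|G_c\cap B_r(x)|$. The isoperimetric inequality then gives $\kappa=\kappa(n)>0$ with
\begin{equation}
|G_c\cap B_r(x)|\geq\kappa r^{n+1}\qquad(x\in\overline{G_c},\ r>0,\ c\geq1/2).
\label{eq:density}
\end{equation}

\section{Proof of the inequality}
\label{sec:inequality}

Let $h$ be the second fundamental form of $\Sigma_c^\reg$, and let $H_\partial$ be the divergence of $\eta$ along $\partial\Sigma_c^\reg$. By Lemma~\ref{lem:variation}, the second variation of $\mathfrak J_c$ with normal speed $\varphi\in C_c^\infty(\Sigma_c^\reg)$ is
\begin{equation}
Q(\varphi)=\int_{\Sigma_c^\reg}\bigl(|\nabla\varphi|^2-|h|^2\varphi^2\bigr)
+\int_{\partial\Sigma_c^\reg}\Bigl(H_\partial-\frac{H_S}{\sin\theta}\Bigr)\varphi^2.
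\label{eq:Q}
\end{equation}
Such a function $\varphi$ vanishes near $Z_c$, but need not vanish on $\partial\Sigma_c^\reg$.

We call $\Sigma_c$ \emph{round} if $H_S=0$ on $\partial\Sigma_c^\reg$ and the closure of each component of $\Sigma_c^\reg$ is a flat round $n$-ball.

\begin{proposition}
\label{prop:torsion}
Suppose that $\Sigma_c\neq\varnothing$. There are nonnegative functions $\varphi_i\in C_c^\infty(\Sigma_c^\reg)$ such that
\begin{equation}
\lim_{i\to\infty}\int_{\partial\Sigma_c^\reg}\varphi_i=|\Sigma_c|,
\qquad
\limsup_{i\to\infty}Q(\varphi_i)\leq\frac{n-1}{n}|\Sigma_c|.
\label{eq:torsion}
\end{equation}
The inequality is strict unless $\Sigma_c$ is round.
\end{proposition}

\begin{proof}
We drop the index $c$ and write $\Gamma=\partial\Sigma^\reg$ and $\Sigma^\circ=\Sigma^\reg\setminus\Gamma$. Integrals without a specified domain are taken over $\Sigma^\reg$. Let $\zeta_k$ be the cutoff functions of Lemma~\ref{lem:cutoff}.

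\medskip
\emph{Step 1.} We solve a torsion problem whose source vanishes near $Z$. Since $\Sigma$ is bounded and $\Div_\Sigma x=n$, every $\phi\in C_c^\infty(\Sigma^\circ)$ satisfies
\[
n\int\phi^2=-2\int\phi\,x\cdot\nabla\phi\leq C\|\phi\|_{L^2}\|\nabla\phi\|_{L^2}.
\]
So the Poincar\'e inequality holds on the closure $H_0^1$ of $C_c^\infty(\Sigma^\circ)$ in $H^1$. Fix $\rho\in C_c^\infty(\Sigma^\reg)$ with $0\leq\rho\leq1$, and let $u\in H_0^1$ solve
\[
\Delta u=-\rho.
\]
Then $u\geq0$, $u$ is smooth on $\Sigma^\reg$ and vanishes on $\Gamma$, and $\|\nabla u\|_{L^2}$ is bounded independently of $\rho$. On a component of $\Sigma^\reg$ where $\rho\equiv0$, we have $u\equiv0$. On every other component, the strong maximum principle and the Hopf lemma give $u>0$ in the interior and $\partial_\eta u<0$ on the boundary. Hence
\[
f=\Bigl(|\nabla u|^2+\frac{2u}{n}\Bigr)^{1/2}
\]
is smooth on $\Sigma^\reg$, and on each component it is either positive or identically zero.

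\medskip
\emph{Step 2.} We show that $u\leq Cd$, where $d=\operatorname{dist}(\cdot,S)$ and $C$ may depend on $\rho$ and $\Sigma$. By Lemma~\ref{lem:obstacle} and compactness, there is $\delta>0$ with the following property. Near each $x\in\Sigma$ with $d(x)\leq\delta$, the function $d$ is smooth on $\overline M$, and $H_S\geq0$ at the point of $S$ nearest to $x$. If $\kappa_1,\dots,\kappa_n$ are the principal curvatures at that point, then
\[
\Delta_{\R^{n+1}}d=-\sum_i\frac{\kappa_i}{1-d\kappa_i}\leq-H_S\leq0.
\]
The Euclidean Hessian $D^2d$ annihilates $Dd$, and $|\nu-(\nu\cdot Dd)Dd|=|\nabla d|$, where $\nabla$ is the gradient on $\Sigma$. Since $\Sigma$ is minimal, there is $L>0$ such that
\[
\Delta d=\Delta_{\R^{n+1}}d-D^2d(\nu,\nu)\leq L|\nabla d|^2
\qquad\text{on }\Sigma^\circ\cap\{d\leq\delta\}.
\]
Consequently, $w=1-\exp(-L\min\{d,\delta\})$ is Lipschitz, positive, and weakly superharmonic on $\Sigma^\circ$.

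The support of $\rho$ is compact in $\Sigma^\reg$, and $\Sigma^\reg$ meets $S$ transversely. So $u\leq Cw$ on this support for some $C$. The function $\phi=(u-Cw)_+$ belongs to $H_0^1$ and vanishes there. Therefore
\[
\int|\nabla\phi|^2=\int\rho\phi-C\int\nabla w\cdot\nabla\phi\leq0.
\]
Thus $u\leq Cw\leq CLd$ on all of $\Sigma^\reg$.

\medskip
\emph{Step 3.} We control $f$ near $Z$. Test the equation for $u$ with $\chi^2u$, where $\chi$ is a standard cutoff function for $B_r(p)\subset B_{2r}(p)$. By \eqref{eq:area-growth},
\[
\int_{B_r(p)}|\nabla u|^2\leq Cr^{n-2}\sup_{B_{2r}(p)}u^2+Cr^n\sup_{B_{2r}(p)}u.
\]
By Step 2, for $r\leq1$ the integral of $f^2$ over $\Sigma\cap B_r(p)$ is at most $Cr^{n-2}$ for every $p$, and at most $Cr^n$ if $p\in S$. Lemma~\ref{lem:cutoff} now gives
\begin{equation}
\int f^2|\nabla\zeta_k|^2\longrightarrow0.
\label{eq:cutoff-error}
\end{equation}
On $\Gamma$ we have $f=-\partial_\eta u$. So for $q=1,2$,
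\begin{equation}
\int_\Gamma\zeta_k^qf=\int\zeta_k^q\rho-\int\nabla(\zeta_k^q)\cdot\nabla u\longrightarrow\int\rho.
\label{eq:boundary-integral}
\end{equation}

\medskip
\emph{Step 4.} We compute on the components where $f>0$. Let $g$ be the induced metric and $\mathsf B=\nabla^2u+g/n$. Then
\[
f\nabla f=\mathsf B(\nabla u),\qquad
|\mathsf B|^2=|\nabla^2u|^2-\frac{2\rho}{n}+\frac1n.
\]
The Gauss equation gives $\operatorname{Ric}(\nabla u,\nabla u)=-|h(\nabla u)|^2$. By the Bochner formula,
\[
f\Delta f+|\nabla f|^2=\tfrac12\Delta f^2
=|\mathsf B|^2-|h(\nabla u)|^2-\frac{1-\rho}{n}-\nabla\rho\cdot\nabla u.
\]
We use $|\nabla f|^2\leq|\mathsf B|^2|\nabla u|^2/f^2$, $|h(\nabla u)|^2\leq|h|^2|\nabla u|^2$, and $f^2-|\nabla u|^2=2u/n$ to obtain
\begin{equation}
f(\Delta f+|h|^2f)\geq\mathcal D-\frac{1-\rho}{n}-|\nabla\rho||\nabla u|,
\qquad
\mathcal D:=\frac{2u}{n}\Bigl(\frac{|\mathsf B|^2}{f^2}+|h|^2\Bigr).
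\label{eq:interior}
\end{equation}
On $\Gamma$ we have $\nabla u=-f\eta$ and $-\rho=\Delta u=\nabla^2u(\eta,\eta)-H_\partial f$. Hence $\partial_\eta f=-\mathsf B(\eta,\eta)=\rho-H_\partial f-1/n$, and
\begin{equation}
\partial_\eta f+H_\partial f\leq\frac{n-1}{n}.
\label{eq:robin}
\end{equation}
On the components where $f\equiv0$, set $\mathcal D=0$. Then \eqref{eq:interior} and \eqref{eq:robin} hold there too. Integration by parts in \eqref{eq:Q} gives
\begin{align}
Q(\zeta_kf)
&=\int f^2|\nabla\zeta_k|^2-\int\zeta_k^2f(\Delta f+|h|^2f)
+\int_\Gamma\zeta_k^2f\Bigl(\partial_\eta f+H_\partial f-\frac{H_Sf}{\sin\theta}\Bigr)\notag\\
&\leq\int f^2|\nabla\zeta_k|^2+\frac{n-1}{n}\int_\Gamma\zeta_k^2f
+\int\Bigl(\frac{1-\rho}{n}+|\nabla\rho||\nabla u|\Bigr)\notag\\
&\qquad-\int\zeta_k^2\mathcal D-\frac1{\sin\theta}\int_\Gamma\zeta_k^2H_Sf^2.
\label{eq:Q-bound}
\end{align}

\medskip
\emph{Step 5.} We let the source tend to $1$. Take $\rho=\zeta_i$, with associated functions $u_i$, $f_i$, $\mathcal D_i$. Since $\zeta_i\to1$ in $H^1$ and $\|\nabla u_i\|_{L^2}$ is bounded, the third integral in the bound \eqref{eq:Q-bound} tends to zero. Choose $k(i)\geq i$ so large that the errors in \eqref{eq:cutoff-error} and \eqref{eq:boundary-integral} are less than $1/i$. Then $\varphi_i=\zeta_{k(i)}f_i$ satisfies \eqref{eq:torsion}, because $\mathcal D_i\geq0$ and $H_S\geq0$ on $\Gamma$.

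Suppose that equality holds in \eqref{eq:torsion}. The functions $u_i$ converge in $H_0^1$ to the solution $u_\infty$ of $\Delta u_\infty=-1$. On each compact subset of $\Sigma^\reg$ we eventually have $\zeta_i=1$, so the convergence is smooth there. Moreover, $u_\infty>0$ on $\Sigma^\circ$ and $f_\infty>0$ on $\Sigma^\reg$. The last two terms of \eqref{eq:Q-bound} therefore force
\[
h=0,\qquad\nabla^2u_\infty=-g/n,\qquad H_S=0\ \text{ on }\Gamma.
\]
Each component $\Sigma'$ of $\Sigma^\reg$ thus lies in a hyperplane, and $u_\infty=(r^2-|x-x_0|^2)/(2n)$ on $\Sigma'$ for some $r>0$ and some $x_0$ in that hyperplane. Let $\mathbb B$ be the open $n$-ball in the hyperplane with center $x_0$ and radius $r$. The interior of $\Sigma'$ lies in $\mathbb B$ and its boundary lies in $\partial\mathbb B$. So the interior is open and closed in $\mathbb B\setminus Z$, which is connected by \eqref{eq:singular}. Hence $\overline{\Sigma'}=\overline{\mathbb B}$.
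\end{proof}

Define
\[
\mu(c)=\sqrt{1-c^2}\,\Bigl(\frac{a(c)}{\omega_n}\Bigr)^{\frac{n-1}{n}}.
\]
For $n=2$, this is the free-energy mass of \cite{EK}.

\begin{theorem}
\label{thm:monotone}
If $A_S>0$, then $\mu$ is positive and nondecreasing on $(0,1)$. If in addition $\mu$ is constant, then $s$ is continuous and every $\Sigma_c$ is round.
\end{theorem}

\begin{proof}
Positivity follows from $a(c)\geq A_S$. Let $c$ be a point at which the monotone function $s$ is differentiable. Fix a nonnegative $\varphi\in C_c^\infty(\Sigma_c^\reg)$, let $E^\tau$ be the variation in Lemma~\ref{lem:variation}, and set
\[
b=\frac1{\sin\theta}\int_{\partial\Sigma_c^\reg}\varphi,
\qquad\lambda=\frac{n}{(n-1)\sin\theta}.
\]
As $\varepsilon\downarrow0$,
\[
j(c+\varepsilon)\leq\mathfrak J_c(E^{\lambda\varepsilon})-\varepsilon\,\mathfrak s(E^{\lambda\varepsilon})
=j(c)-\varepsilon s(c)+\varepsilon^2\Bigl(\frac{\lambda^2}2Q(\varphi)-\lambda b\Bigr)+o(\varepsilon^2).
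\]
By \eqref{eq:j-s}, the left side equals $j(c)-\varepsilon s(c)-\varepsilon^2s'(c)/2+o(\varepsilon^2)$. Hence $s'(c)\geq2\lambda b-\lambda^2Q(\varphi)$. Inserting the functions of Proposition~\ref{prop:torsion}, we obtain
\[
s'(c)\geq\frac n{n-1}\,\frac{a(c)}{1-c^2}.
\]
By \eqref{eq:a-s}, $a'(c)=c\,s'(c)$. Therefore
\begin{equation}
(\log a)'(c)\geq\frac n{n-1}\,\frac{c}{1-c^2},
\label{eq:ode}
\end{equation}
with strict inequality unless $\Sigma_c$ is round. This holds for almost every $c$. Since $\log a$ is nondecreasing, its increments dominate the integral of its derivative. Integrating \eqref{eq:ode} shows that $\mu$ is nondecreasing.

If $\mu$ is constant, then $a$ is smooth. By \eqref{eq:a-s}, $s$ is differentiable everywhere. Equality then holds in \eqref{eq:ode} at every $c$, so every $\Sigma_c$ is round.
\end{proof}

We next show that the contact set escapes to infinity as $c\uparrow1$. The argument is a form of the strong maximum principle of Solomon and White \cite{SolomonWhite}.

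\begin{lemma}
\label{lem:escape}
Either $E_0=\varnothing$ and $M$ is a half-space, or every compact subset of $S$ is disjoint from $\overline{G_c}$ for all $c$ sufficiently close to $1$.
\end{lemma}

\begin{proof}
Let $Y=\bigcap_c\overline{G_c}$. If the second alternative fails, then $Y\cap S\neq\varnothing$.

\medskip
\emph{Step 1.} Suppose that $w$ is smooth near $p\in Y$, that $Dw(p)\neq0$, and that $w|_Y$ has a local maximum at $p$. We claim that $X=Dw/|Dw|$ satisfies $\Div X(p)\leq0$.

Assume not. Subtracting $w(p)+|x-p|^4$, we may suppose that $w(p)=0$, that $\Div X\geq\delta>0$ on a closed ball $\overline B$ centered at $p$, and that $w<-2\varepsilon<0$ on $Y\cap\partial B$. Let $c_i\uparrow1$. For large $i$, we have $w<-2\varepsilon$ on $\overline{G_{c_i}}\cap\partial B$. After a slight decrease of $\varepsilon$, the level set $\{w=-\varepsilon\}\cap B$ meets $S$ and each $\Sigma_{c_i}$ in $\HH^n$-null sets. Put
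\begin{gather*}
U_i=G_{c_i}\cap B\cap\{w>-\varepsilon\},\\
\alpha_i=|\Sigma_{c_i}\cap B\cap\{w>-\varepsilon\}|,\qquad
\beta_i=\HH^n(G_{c_i}\cap B\cap\{w=-\varepsilon\}).
\end{gather*}
Comparison with $E_{c_i}\cup U_i$ gives $\alpha_i+c_i|U_i|_S\leq\beta_i$. By the divergence theorem,
\[
\delta|U_i|\leq\alpha_i+|U_i|_S-\beta_i\leq(1-c_i)|S\cap B|\longrightarrow0.
\]
This contradicts \eqref{eq:density}, since $p\in\overline{G_{c_i}}$.

\medskip
\emph{Step 2.} We show that $Y\cap S$ is open in $S$ and that $H_S=0$ on it. Near $p\in Y\cap S$, rotate the coordinates so that $M$ lies above the graph of a function $\gamma$. By Lemma~\ref{lem:obstacle}, this graph has $H_S\geq0$. Step 1 with $w=\gamma(y)-x_{n+1}$ gives $H_S(p)=0$.

If $Y\cap S$ is not a neighborhood of $p$, there is a small closed ball $\overline{B_r(y_1)}\subset\R^n$ over which the graph meets $Y$ at exactly one point, lying over some $y_0\in\partial B_r(y_1)$. Consider the Hopf barrier
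\[
\gamma_\varepsilon(y)=\gamma(y)+\varepsilon\bigl(\exp(-\alpha|y-y_1|^2)-\exp(-\alpha r^2)\bigr).
\]
Fix a small closed ball $B'$ centered at $y_0$, then take $\alpha$ large and $\varepsilon>0$ small. The graph of $\gamma_\varepsilon$ has positive mean curvature over $B'$. It lies strictly below $Y$ over $\partial B'$, and it meets $Y$ over $y_0$. So the restriction of $w=\gamma_\varepsilon(y)-x_{n+1}$ to $Y$ has a local maximum over the interior of $B'$. This contradicts Step 1.

\medskip
\emph{Step 3.} We identify $M$. By Step 2, $Y$ contains a component $S'$ of $S$, and $S'$ is minimal. It is therefore noncompact. Since $S'\subset\overline{G_{1/2}}$, the set $S'\setminus S_+$ is bounded, so $S'$ coincides with $S_+$ outside a compact set. As $D\psi\to0$, its area density at infinity is $1$. By the monotonicity formula, $S'$ is a hyperplane. The connected set $M$ lies above $S'$ and contains $M_+$, so $S\setminus S'$ is compact.

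The wet part of $S$ is contained in $S\setminus S'$ for every $c$. Thus
\[
a(c)=j(c)+c\,s(c)\leq P(E_*;M)+|S\setminus S'|,
\]
and $\mu(c)\to0$ as $c\uparrow1$. Theorem~\ref{thm:monotone} forces $A_S=0$, and Lemma~\ref{lem:positive} gives $E_0=\varnothing$. Hence $H_S\geq0$ on all of $S$. If $S\setminus S'$ were nonempty, we would have $H_S<0$ at a point of it farthest from a fixed point of $S'$. So $M$ is a half-space.
\end{proof}

The last step is a flux computation, as in \cite{EK}.

\begin{proposition}
\label{prop:limit}
In the second alternative of Lemma~\ref{lem:escape}, we have
\[
m_+(S)>0,\qquad\limsup_{c\uparrow1}\mu(c)\leq m_+(S).
\]
\end{proposition}

\begin{proof}
Below, $o(1)$ refers to $c\uparrow1$. For $c$ close to $1$, the set $\overline{G_c}\cap S$ lies in the graph of $\psi$ over $\{|y|>R(c)\}$, where $R(c)\to\infty$. Let $\Omega_c\subset\R^n$ be the complement of the projection of $S_c$. It is compact and contains $B_{R(c)}$, and its boundary lies in the projection of $\Sigma_c\cap S$. Since $j(c)\leq P(E_*;M)$ and $|\Omega_c|\to\infty$,
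\[
a(c)\leq P(E_*;M)+\int_{\Omega_c}\sqrt{1+|D\psi|^2}=(1+o(1))|\Omega_c|.
\]
Write $\Gamma=\partial\Sigma_c^\reg$. By \eqref{eq:singular} and the isoperimetric inequality in $\R^n$,
\begin{equation}
\HH^{n-1}(\Gamma)\geq\HH^{n-1}(\partial\Omega_c)\geq n\omega_n\Bigl(\frac{|\Omega_c|}{\omega_n}\Bigr)^{\frac{n-1}n}>0.
\label{eq:isoperimetric}
\end{equation}

Fix $c$, and let $\zeta_k$ be as in Lemma~\ref{lem:cutoff}. The function $x_{n+1}$ is harmonic on $\Sigma_c^\reg$, so
\[
\int_\Gamma\zeta_k\,\eta\cdot e=\int_{\Sigma_c}\nabla\zeta_k\cdot e\longrightarrow0.
\]
On $S_c$ we have $\Delta_Sx_{n+1}=-H_S\,\nu_S\cdot e\geq0$. Multiply by $\zeta_k$ and integrate over $S_c\cap\{|y|<r\}$ for a large $r$. The boundary term on $\{|y|=r\}$ is $n\omega_n$ times the expression in \eqref{eq:mass}, which is at most $n\omega_nm_+(S)$. The outward conormal on $\Gamma$ is $-\bar\eta$. Hence
\[
n\omega_nm_+(S)\geq\limsup_{k\to\infty}\int_\Gamma\zeta_k\,\bar\eta\cdot e
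=\sin\theta\,\limsup_{k\to\infty}\int_\Gamma\zeta_k\,\nu\cdot e,
\]
where we used \eqref{eq:frame}. On $\Gamma$ we have $|\nu+\nu_S|\leq\theta$ and $|\nu_S+e|=o(1)$. So $\nu\cdot e=1-o(1)$ uniformly, and
\[
n\omega_nm_+(S)\geq(1-o(1))\sin\theta\,\HH^{n-1}(\Gamma).
\]
Together with \eqref{eq:isoperimetric} and the bound for $a(c)$, this gives both assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $E_0=\varnothing$ and $M$ is a half-space, then $m_+(S)=A_S=0$. In every other case, $m_+(S)>0$ by Lemma~\ref{lem:escape} and Proposition~\ref{prop:limit}. This settles the case $A_S=0$. If $A_S>0$, then Theorem~\ref{thm:monotone} and Proposition~\ref{prop:limit} give
\begin{equation}
m_+(S)\geq\mu(c)\geq\lim_{c'\downarrow0}\mu(c')\geq\Bigl(\frac{A_S}{\omega_n}\Bigr)^{\frac{n-1}n}
\qquad(0<c<1).
\label{eq:chain}
\end{equation}
This proves \eqref{eq:main}. The equality case for $A_S>0$ is Theorem~\ref{thm:rigidity}.
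\end{proof}

\section{Rigidity and sharpness}
\label{sec:rigidity}

\begin{theorem}
\label{thm:rigidity}
If $A_S>0$, then equality holds in \eqref{eq:main} exactly in the situation described in Theorem~\ref{thm:main}.
\end{theorem}

\begin{proof}
In that situation, $m_+(S)=\ell^{n-1}$ and $A_S=|D_\ell|=\omega_n\ell^n$, so equality holds. Conversely, assume equality. By \eqref{eq:chain}, $\mu\equiv m_+(S)$. By Theorem~\ref{thm:monotone}, $s$ is continuous and every $\Sigma_c$ is round. The first conclusion of \eqref{eq:torsion} shows that $\partial\Sigma_c^\reg\neq\varnothing$. We use repeatedly that, by \eqref{eq:singular}, removing $Z_c$ does not disconnect a connected $n$-manifold.

\medskip
\emph{Step 1.} We show that every dry part is minimal. Suppose that $H_S\neq0$ on a small connected open set $U\Subset S_{c_0}$. By roundness, $U$ is disjoint from $\partial\Sigma_c^\reg$ for every $c$. So for each $c$, the set $U\setminus Z_c$ is entirely wet or entirely dry. It is dry for $c=c_0$, and by Lemma~\ref{lem:escape} it is wet for $c$ close to $1$. Since the wet parts increase with $c$, the function $s$ has a jump of size at least $|U|$. This is a contradiction. Thus each $S_c$ is minimal, and hence real analytic.

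\medskip
\emph{Step 2.} We identify the end. Choose $R$ such that the graph $S^R$ of $\psi$ over $\{|y|>R\}$ lies in $S_{1/2}$. For $c$ close to $1$, there is a point $p\in\partial\Sigma_c^\reg\cap S^R$. Near $p$, the boundary $\partial\Sigma_c^\reg$ is a piece of a round sphere, of center $x_0$ and radius $r$, say. The normal $\nu$ is constant there, and \eqref{eq:frame} reads
\[
\nu_S=\sin\theta\,\frac{x-x_0}{r}-\cos\theta\,\nu.
\]
These are the Cauchy data of a catenoid with axis $x_0+\R\nu$, where the normal is chosen to point away from the axis. By uniqueness in the analytic Cauchy problem for the minimal surface equation, $S$ agrees with this catenoid near $p$. By analytic continuation, the connected hypersurface $S^R$ lies in it. Since $\nu_S\to-e$ at infinity, the axis is vertical and $S^R$ contains a tail of the upper end. After a translation, the catenoid is $\Cat_\ell$ with $\ell^{n-1}=m_+(S)$.

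\medskip
\emph{Step 3.} We identify $\Sigma_c$ for an arbitrary $c\in(0,1)$. Let $T_c$ be the unbounded component of $S_c$. By analytic continuation, $T_c$ is an open subset of $\Cat_\ell$, and $\nu_S$ points away from the axis on $T_c$. The relative boundary of $T_c$ lies in $\Sigma_c$. It is not contained in $Z_c$, since otherwise $T_c$ would contain $\Cat_\ell\setminus Z_c$, whereas $T_c\setminus S_+$ is bounded. So it contains an open piece $\Gamma'$ of $\partial\Sigma_c^\reg$. This piece lies in the boundary sphere of a flat ball $\mathbb B\subset\Sigma_c$, of radius $r$, say.

Along $\Gamma'$, the hypersurfaces $S$ and $\Cat_\ell$ have the same second fundamental form, by continuity. Differentiating \eqref{eq:frame} shows that all directions tangent to $\Gamma'$ are principal, with curvature $\sin\theta/r>0$. On the catenoid, the principal directions of positive curvature are those tangent to the parallels. Hence $\partial\mathbb B$ is a parallel, at some height $z(c)$, and $\nu=\pm e$ on $\mathbb B$. By \eqref{eq:catenoid},
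\[
r^{n-1}\sin\theta=\ell^{n-1}=\mu(c).
\]
So $|\mathbb B|=a(c)$, and therefore $\Sigma_c=\overline{\mathbb B}$. It follows that $T_c=\Cat_\ell\cap\{x_{n+1}>z(c)\}$. Since $\bar\eta$ points into $T_c$, \eqref{eq:frame} gives $\nu=e$ and $\nu_S\cdot e=-c$ along $\Gamma'$. Thus $z(c)>0$, and $z(c)\downarrow0$ as $c\downarrow0$.

Any other component of $S_c$ would be bounded. Its boundary would lie in $Z_c$, because $T_c$ occupies the dry side of every regular boundary point. Its closure would then be a compact minimal component of $S$, which is impossible. So $S_c=T_c$ and $\partial G_c\subset T_c\cup\overline{\mathbb B}$. The open set $G_c$ contains a tail of $M_+$ and omits the points just below $T_c$. Hence
\[
G_c=K_\ell\cap\{x_{n+1}>z(c)\}.
\]

\medskip
\emph{Step 4.} We let $c\downarrow0$. Step 3 gives $K_\ell\subset M\setminus E_0$ and $\Cat_\ell^+\subset S$. So $M\setminus\overline{K_\ell}\in\mathscr C$, and
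\begin{equation}
A_S\leq P(M\setminus\overline{K_\ell};M)=|D_\ell\cap M|\leq\omega_n\ell^n=A_S.
\label{eq:attained}
\end{equation}
Thus $A_S$ is attained.

Suppose that an interior point $p$ of $D_\ell$ lies on $S$. We claim that $H_S\geq0$ near $p$. In case (b) of Definition~\ref{def:horizon}, this is assumed. In case (a), it suffices to exclude $p\in\partial D$. At such a point $E_0$ would have density $1/4$, while $K_\ell\subset M\setminus E_0$ and $M$ both have density $1/2$. This proves the claim. Near $p$, the hypersurface $S$ is a mean-convex graph touching $D_\ell$ from below, so it agrees with $D_\ell$ by the strong maximum principle. By connectedness, $D_\ell\subset S$, which contradicts \eqref{eq:attained}. Hence the interior of $D_\ell$ lies in $M$.

Finally, we argue as in \cite{Li}. Let $\Sigma\subset\overline{K_\ell}$ be a connected compact free-boundary minimal hypersurface. Since $x_{n+1}$ is harmonic on $\Sigma$, we have $\int_{\partial\Sigma}\nu_S\cdot e=0$. On $\Cat_\ell^+$, the integrand is negative except on the waist. So $\partial\Sigma\subset\partial D_\ell$, the function $x_{n+1}$ vanishes on $\Sigma$, and $\Sigma=D_\ell$.
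\end{proof}

The catenoid shows that \eqref{eq:main} is sharp in every dimension.

\begin{proof}[Proof of Corollary~\ref{cor:minimal}]
If equality holds, then $S$ is a hyperplane or contains a half-catenoid, by Theorem~\ref{thm:main}. In the latter case, $S$ is a catenoid by analyticity. For the hyperplane, both sides of \eqref{eq:main} vanish. For $S=\Cat_\ell$, the domain $M$ is the side containing the axis, and $m_+(S)=\ell^{n-1}$. The vertical lines through the interior of $D_\ell$ lie in $M$. For any $E\in\mathscr C$, each of them starts in $E$ and ends outside $E$. Slicing gives $P(E;M)\geq\omega_n\ell^n$, with equality for $E=M\cap\{x_{n+1}<0\}$. Hence $A_S=\omega_n\ell^n$.
\end{proof}

\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{theorem}{0}
\setcounter{equation}{0}

Fix $c\in(0,1)$. The first lemma supplies the cutoff functions used at the singular set.

\begin{lemma}
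\label{lem:cutoff}
There are smooth functions $\zeta_k:\R^{n+1}\to[0,1]$ that vanish near $Z_c$, equal $1$ outside its $3/k$-neighborhood, and satisfy
\[
\int_{\Sigma_c}|D\zeta_k|^2+\int_S|D\zeta_k|^2\longrightarrow0.
\]
Moreover, $\int_{\Sigma_c}F|D\zeta_k|^2\to0$ for every measurable $F\geq0$ such that, for some $C$ and all $r\leq1$,
\[
\int_{\Sigma_c\cap B_r(p)}F\leq
\begin{cases}
Cr^n,&p\in Z_c\cap S,\\
Cr^{n-2},&p\in Z_c\cap M.
\end{cases}
\]
\end{lemma}

\begin{proof}
If $Z_c=\varnothing$, take $\zeta_k=1$. Otherwise, by \eqref{eq:singular} and compactness, $Z_c$ is covered by finitely many balls $B_{r_i}(p_i)$ with $p_i\in Z_c$, $r_i<1/k$, and
\[
\sum_{p_i\in S}r_i^{n-2}+\sum_{p_i\in M}r_i^{n-4}<\frac1k.
\]
Let $\zeta_k$ be a fine mollification of $\min_i\min\{1,(|x-p_i|/r_i-1)_+\}$. Then
\[
|D\zeta_k|^2\leq\sum_ir_i^{-2}\chi_{B_{3r_i}(p_i)}.
\]
The assertions follow by summation, using \eqref{eq:area-growth} and the smoothness of $S$.
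\end{proof}

The second lemma puts the standard variation formulas in the form \eqref{eq:Q}.

\begin{lemma}
\label{lem:variation}
For every nonnegative $\varphi\in C_c^\infty(\Sigma_c^\reg)$, there are sets $E^\tau\in\mathscr C$, $\tau\geq0$, such that
\[
\mathfrak J_c(E^\tau)=j(c)+\frac{\tau^2}2Q(\varphi)+o(\tau^2),
\qquad
\mathfrak s(E^\tau)=s(c)+\frac{\tau}{\sin\theta}\int_{\partial\Sigma_c^\reg}\varphi+o(\tau).
\]
\end{lemma}

\begin{proof}
By transversality, there is a smooth vector field $X_0$ near the support of $\varphi$ that is tangent to $S$ and satisfies $X_0\cdot\nu=1$ on $\Sigma_c$. Multiply it by a nonnegative extension of $\varphi$ with compact support in that neighborhood, away from $Z_c$. Let $E^\tau$ be the image of $E_c$ under the flow of the resulting field. Trajectories cross $\Sigma_c$ only outward, so $E^\tau\supset E_c\supset E_0$ for $\tau\geq0$. By \eqref{eq:frame}, $X_0\cdot\bar\eta=1/\sin\theta$ on the boundary. This gives the expansion of $\mathfrak s$.

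The first variation of $\mathfrak J_c$ vanishes. Let $h$ and $h_S$ be the second fundamental forms defined by the derivatives of $\nu$ and $\nu_S$. By \cite{RosSouam} (see also \cite{WangXia}), the second variation is
\[
\int_{\Sigma_c^\reg}\bigl(|\nabla\varphi|^2-|h|^2\varphi^2\bigr)
-\int_{\partial\Sigma_c^\reg}\Bigl(\frac{h_S(\bar\eta,\bar\eta)}{\sin\theta}+\cot\theta\,h(\eta,\eta)\Bigr)\varphi^2.
\]
Take the divergence of the first identity in \eqref{eq:frame} along $\partial\Sigma_c^\reg$. Since $\operatorname{tr}h=0$,
\[
H_S-h_S(\bar\eta,\bar\eta)=\sin\theta\,H_\partial+\cos\theta\,h(\eta,\eta).
\]
Substitution gives \eqref{eq:Q}.
\end{proof}

\end{document}
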